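# The Brillouin line of topologically disordered systems at finite density

Claude

*Autonomous unpublished manuscript*

**Abstract.** The low momentum limit of the dynamical structure factor of scalar euclidean random matrices is computed at fixed density, without expanding in $1/\rho$. For a class of spring functions that includes the three-dimensional Gaussian, we prove that the spectral line of a single large sample becomes a Lorentzian of width proportional to $p^{d+1}$. The coefficient is given exactly in terms of the static response to a uniform strain. In three dimensions the half-width is asymptotically at least $c\,p^4/(8\pi\rho)$, where $c$ is the speed of sound.

## I. Introduction

Inelastic X-ray scattering on glasses shows a Brillouin peak whose position grows linearly with the exchanged momentum $p$. At THz frequencies its width hardly depends on temperature, and it is therefore attributed to structural disorder. Whether this width grows as $p^2$ or as $p^4$, the Rayleigh law, was debated for a long time.

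Euclidean random matrices [1] are the simplest off-lattice model in which the question can be posed. Martin-Mayor, Mézard, Parisi and Verrocchio [2] expanded the resolvent in the inverse density $1/\rho$. They obtained a width $p^{d+1}$ at one loop and a dominant width $p^{d-1}$ at two loops. Ganter and Schirmacher [3] found that the latter term cancels, and Grigera *et al.* [4] extended the cancellation to every order. Self-consistent theories [5,6] and simulations [7] also favour the Rayleigh law. Mode coupling and fluctuating elasticity arguments relate its coefficient to the fluctuations of the elastic constants [8].

These results are formal, approximate or numerical, and they do not control the line at a given density. The perturbative series is singular at the peak. It also misses the large holes of the configuration, whose probability is exponentially small in $\rho$ and which contain arbitrarily weak springs. On the rigorous side, kinetic limits are known for weak disorder [9,10]. For disorder of fixed strength, the homogenization theory of waves [11] assumes uniform ellipticity and stops well before the scattering time. Here we determine the line at every density, with a resolution finer than its width.

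Let $\mathcal X$ be a Poisson configuration of density $\rho$, with $N$ points, in a periodic box of side $L$ and dimension $d\ge2$. The matrix acts on functions on $\mathcal X$ as

$$
(Mv)(y)=\sum_{y'\in\mathcal X}f(y-y')\,[v(y)-v(y')].\tag{1}
$$

The spring function is radial and satisfies

$$
C^{-1}e^{-C|x|^{a}}\le f(x)\le Ce^{-|x|^{a'}/C},\qquad 0<a'\le1\le a<d.\tag{2}
$$

This includes exponential springs for $d\geq2$ and the Gaussian springs of [2] for $d\ge3$.

Write $e_q(x)=e^{iq\cdot x}$ and $(v,u)=\sum_y\overline{v(y)}u(y)$. The momentum $p$ points along an axis of the box, and $L\in(2\pi/p)\mathbb N$. With $E_n,\phi_n$ the eigenvalues and eigenvectors of $M$, the structure factor and the resolvent of one sample are

$$
S_E(p,E)=\frac1N\sum_n|(\phi_n,e_p)|^2\delta(E-E_n),\qquad G(p,z)=\frac1N\big(e_p,(z-M)^{-1}e_p\big).
$$

In frequency space, $S(p,\omega)=2\omega S_E(p,\omega^2)$.

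Section II states the result and proves it. Section III compares it with the $1/\rho$ expansion, and Section IV discusses its scope. The geometric estimates and the dependence on the box size are treated in two appendices.

## II. The low momentum limit

The result involves the harmonic coordinates $\psi(y)\in\mathbb R^d$ of the infinite configuration, that is, its static response to a uniform strain. They solve $M\psi=0$, and only their increments matter. We construct them in Section II B. With $B_*$ the centred ball of unit volume, set

$$
D=\frac1{2d\rho}\,\mathbb E\sum_{y\in\mathcal X\cap B_*}\sum_{y'\in\mathcal X}f(y-y')|\psi(y)-\psi(y')|^2 .\tag{3}
$$

The bare value, obtained with $\psi(y)=y$, is $D_0=\frac\rho{2d}\int f|x|^2dx$.

Now insert a particle at a uniform point $w\in B_*$. Let $\psi^+$ be the new harmonic coordinates, and let $n(w)$ be the particle of $\mathcal X$ nearest to $w$. The polarizability of the inserted particle is the matrix

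$$
\Pi(\mathcal X,w)=\sum_{y\in\mathcal X}f(y-w)\,[\psi(y)-\psi(n(w))]\otimes[\psi^+(y)-\psi^+(w)].
$$

Form $\mathcal X_s$ by keeping each point of $\mathcal X$ with probability $s$ and adding independent Poisson points of density $(1-s)\rho$. Define

$$
\Theta=\frac1{d^2}\int_0^1\mathbb E\,\mathrm{tr}\big[\Pi(\mathcal X,w)^{T}\Pi(\mathcal X_s,w)\big]\,ds .\tag{4}
$$

**Theorem.** *Assume (2) and fix any $\rho>0$. Then $0<D\le D_0$ and $0\le\Theta<\infty$. There are deterministic energies $E_p=(D+o(1))p^2$ such that, as $p\to0$ with $L\ge p^{-11(d+2)}$,*

$$
p^{d+2}S_E(p,E_p+p^{d+2}x)\,dx\ \longrightarrow\ \frac1\pi\frac{\gamma\,dx}{x^2+\gamma^2},\qquad
\gamma=\frac{\pi|\mathbb S^{d-1}|}{2(2\pi)^d}\,\frac{D^2+\Theta}{\rho D},\tag{5}
$$

*weakly, in probability.*

In particular, the same limit holds for the disorder average, with $L\to\infty$ taken first. In frequency space the line is a Lorentzian centred at $\omega_p=\sqrt{E_p}$, with half-width $\Gamma=\gamma p^{d+1}/(2c)$, where $c=\sqrt D$. In three dimensions,

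$$
\boxed{\ \Gamma=\Big(1+\frac{\Theta}{D^2}\Big)\frac{c\,p^4}{8\pi\rho}\ }\tag{6}
$$

Taking characteristic functions, the correlation $N^{-1}(e_p,\cos(t\sqrt M)e_p)$ equals $e^{-\Gamma|t|}\cos\omega_pt+o(1)$, in probability, for $|t|\le C/\Gamma$.

The proof replaces the small parameter $1/\rho$ by $\lambda=p^{d/2}$, the relative fluctuation of the medium over one wavelength. We first rewrite the resolvent in terms of a non-resonant operator (Section II A) and compute its mean (II B). We then show that it is local, with fluctuations of size $\lambda$ (II C). This gives a weak disorder problem, for which we prove the golden rule (II D). Finally we evaluate the vertex (II E) and return to $G$ (II F).

Section II B and Appendix A adapt the hole-filling and sensitivity method of quantitative homogenization [12]. Section II D follows the strategy that Black, Drogin and Hernández devised for the Anderson model [10].

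**Conventions.** Until Appendix B, $L$ is the smallest multiple of $2\pi/p$ above $p^{-10(d+2)}$. We also set $f$ to zero beyond the distance $b=(\log 1/p)^{2/a'}$.

An event is *overwhelming* if its complement has probability $O(p^\infty)$. All our random variables have moments bounded by powers of $1/p$, so such complements can be ignored. We write:

- $X\prec Y$, for deterministic $Y$, if $\|X\|_{L^m}\le C_{m,\delta}\,p^{-\delta}Y$ for all $m$ and all $\delta>0$. This relation is stable under products and under maxima of polynomially many variables.
- $X\lesssim Y$ if $X\le p^{-o(1)}Y$ on an overwhelming event.

The exponent $\kappa>0$ may decrease from line to line. *Cells* are the cubes of a fixed partition of the box, with side between 1 and 2.

We use three published inequalities and identities.

- **Efron–Stein** [13]. Let $F$ depend on independent variables, and let $F^i$ have the $i$-th one resampled. For $m\ge2$,
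$$\|F-\mathbb EF\|_{L^m}\le C_m\Big\|\Big(\sum_i|F-F^i|^2\Big)^{1/2}\Big\|_{L^m}.$$
- **Noncommutative Khintchine** [14], after symmetrization. For independent centred operators $Z_i$ and even $m$, in Schatten norms,
$$\mathbb E\Big\|\sum Z_i\Big\|_m^m\le C_m\,\mathbb E\Big[\mathrm{tr}\Big(\sum Z_iZ_i^*\Big)^{m/2}+\mathrm{tr}\Big(\sum Z_i^*Z_i\Big)^{m/2}\Big].$$
- **Poisson covariance identity** [15]. Let $\Delta_wF(\mathcal X)=F(\mathcal X\cup\{w\})-F(\mathcal X)$. For bounded $F$ in a finite box,
$$\mathbb E|F-\mathbb EF|^2=\rho\int dw\int_0^1ds\;\mathbb E\big[\overline{\Delta_wF(\mathcal X)}\,\Delta_wF(\mathcal X_s)\big].$$

### A. Removing the resonance

Fix a smooth radial $\chi\ge0$ of integral one, supported in the unit ball, and put $\chi_s=s^{-d}\chi(\cdot/s)$. For $\ell=\nu/p$, let $J$ map a function $g$ on the box to the restriction of $\chi_\ell*g$ to $\mathcal X$. Let $m$ denote multiplication by

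$$m_y=1+\sum_{y'}f(y-y')|y-y'|^2.$$

**Lemma 1.** *There are constants $\nu\in(0,1)$ and $\beta>0$ such that, with overwhelming probability, $\|J\|\le C$ and*

$$M+\beta p^2JJ^*\ge(D_0+2)\,p^2m.$$

The proof is in Appendix A. Let $\Omega$ be the event that these bounds hold and $\frac12\le N/\rho L^d\le2$. For $\varepsilon\in[0,D_0+1]$ set

$$
A=M+\beta p^2JJ^*-\varepsilon p^2,\qquad T(\varepsilon)=\beta p^2J^*A^{-1}J .
$$

On $\Omega$ we have $A\ge p^2m$ and $M+p^2\le CA$. Outside $\Omega$ we replace $A^{-1}$ by zero.

On $\Omega$, the Woodbury identity gives

$$
\big(1-T(z/p^2)\big)^{-1}=1+\beta p^2J^*(M-z)^{-1}J .\tag{7}
$$

Plane waves satisfy $Je_q=\hat\chi(\ell q)e_q$. Put $I(k)=\beta\rho\,\hat\chi(\nu k)^2$ and $\tau=1/I(1)$. Then

$$
L^{-d}\big(e_p,(1-T(z/p^2))^{-1}e_p\big)=1-\frac{p^2}{\tau}\frac N{\rho L^d}\,G(p,z).\tag{8}
$$

Thus $T$ determines the line. Unlike $G$, it is regular near the peak.

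### B. The leading order

For $v$ defined on $\mathcal X$, let $\tilde v(x)=v(n(x))$ and $v_r=\chi_r*\tilde v$. Define

$$
[v]_U=\max_{y,y'\in\mathcal X\cap U}\frac{|v(y)-v(y')|}{1+|y-y'|},\qquad\Lambda(v)=[v]+p\max|v|,
$$

where $[v]$ refers to the whole box. The following estimate, proved in Appendix A, controls the holes.

**Lemma 2.** *There is $\alpha\in(0,1]$ with the following property. Fix $0<\delta\le1/(8d)$ and put $r=p^{-\delta}$. With overwhelming probability, for all $x,v,\Lambda$ such that $[v]\le\Lambda$ and $|Mv|\le p^{1/2}\Lambda$ on $B(x,r^2)$,*

$$
[v]_{B(x,4b)}\le r^{-\alpha/8}\Big(r^{d/2}\sup_{B(x,r^2)}|\nabla v_r|+\Lambda\Big).
$$

We also need the response to a change of configuration. Let $v=A^{-1}g_1$ and $u=A^{-1}g_2$ on $\mathcal X$, and let $u'=A'^{-1}g_2$ on another configuration $\mathcal X'$. Extend $v$ and $u'$ to the box by their nearest-particle values. The three equations give

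$$
(g_1,u'-u)_{\mathcal X}=(v,Au')_{\mathcal X}-(v,A'u')_{\mathcal X'}+(v,g_2)_{\mathcal X'}-(v,g_2)_{\mathcal X}.\tag{9}
$$

Suppose that the configurations differ in one cell $Q$, centred at $x_Q$, and that $|g_2|\le Cp^2$. Only terms involving a particle of $Q$ survive on the right. Hence

$$
|(g_1,u'-u)_{\mathcal X}|\lesssim\Lambda_Q(v)\,\big(\Lambda(u')+p\big),\tag{10}
$$

where

$$
\Lambda_Q(v)=[v]_{B(x_Q,4b)}+p\max_{B(x_Q,4b)}|v|+p\,\ell^{-d}\sum_{B(x_Q,3\ell)}|v|.
$$

Clearly $\Lambda_Q(v)\lesssim\Lambda(v)$. By (A2), also $\sum_Q\Lambda_Q(v)^2\lesssim(v,Av)$.

Consider the response to a plane wave, $u^q=p^2A^{-1}e_q$. By translation invariance, $\mathbb E\tilde u^q=c_qe_q$. The amplitude $c_q$ is real by reflection symmetry, and $c_q\prec1$ because $\|u^q\|^2\le N$.

**Lemma 3.** *Uniformly in $q$, $\varepsilon$ and $b\le r\le1/p$, the function $u=u^q$ satisfies*

$$
\Lambda(u)\prec p+|q|,\qquad\sup_x\big(|\nabla(u_r-\mathbb Eu_r)|+p|u_r-\mathbb Eu_r|\big)\prec r^{-d/2}(p+|q|).
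$$

*Proof.* Suppose $\Lambda(u)\prec\Phi$, with $\Phi\ge p+|q|$. This certainly holds for $\Phi=p^{-C}+|q|$.

Let $F$ be $p\,u_r(x)$ or a component of $\nabla u_r(x)$, and write $F=(g_1,u)$. By (A2), $|(g_1,\varphi)|^2\lesssim r^{-d}(\varphi,A\varphi)$ for every $\varphi$. So $v=A^{-1}g_1$ satisfies $(v,Av)\lesssim r^{-d}$.

Resampling a cell changes $F$ in two ways. The change of $u$ is bounded by (10). The change of the nearest-particle map contributes $\lesssim r^{-d}\Lambda(u')$, and it occurs for $\lesssim r^d$ cells only. The Efron–Stein inequality gives

$$
F-\mathbb EF\prec r^{-d/2}\Phi.\tag{11}
$$

A polynomially fine net makes this uniform in $x$.

The equation for $u$ gives $\max|Mu|\prec p\Phi$. Apply Lemma 2 with $r=p^{-\delta}$, and use $\max|u|\lesssim r[u]+\sup|u_r|$. We obtain

$$
\Lambda(u)\prec r^{d/2}(p+|q|)+r^{-\alpha/8}\Phi .
$$

After finitely many iterations, $\Lambda(u)\prec r^{d/2}(p+|q|)$. Since $\delta$ is arbitrary, the first claim follows. The second is (11). ∎

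Let now $q=pk$ with $k$ bounded, and fix $r=p^{-1/(8d)}$. Lemma 3 gives

$$
\max_y|u^q(y)-c_qe_q(y)|\prec p^\kappa,\qquad\max_y|\beta JJ^*u^q(y)-I(k)c_qe_q(y)|\prec p^\kappa.\tag{12}
$$

The second bound also uses the $\ell^{-d/2}$ concentration of smooth Poisson sums.

Thus $\rho c_q=L^{-d}\mathbb E(e_q,u^q)+O(p^\kappa)$. The bound $A\ge p^2$ and the inequality $(e_q,A^{-1}e_q)(e_q,Ae_q)\ge N^2$ then imply

$$
\frac1{D_0k^2-\varepsilon+I(k)}-o(1)\le c_q\le1+o(1).\tag{13}
$$

**Construction of $\psi$.** Take all boxes from one infinite Poisson process. Call $v$ *admissible with slope* $\xi$ if, uniformly on $B(0,r^2)$,

$$
[v]\prec1,\qquad Mv\prec p,\qquad\nabla v_r-\xi\prec r^{-d/2}.
$$

By Lemma 2, two admissible functions with the same slope satisfy $[v-v']_{B(0,4b)}\prec p^\kappa$. By Lemma 3, $u^q/p$ is admissible with slope $ic_qk$.

Put $\psi_j^{(p)}=u^q/(ipc_q)$, with $\varepsilon=0$ and $q$ of length $p$ along the $j$-th axis. For $p'\in[p/2,p]$, both $\psi_j^{(p)}$ and $\psi_j^{(p')}$ are admissible at scale $p$, with the same slope. Their different truncations of $f$ produce only $O(p^\infty)$ errors. Summing over dyadic scales shows that the increments of $\psi^{(p)}$ converge in every $L^m$. The limit $\psi$ satisfies

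$$
[\psi]_{B(0,4b)}\prec1,\qquad[u^q-ic_q\,q\cdot\psi]_{B(0,4b)}\prec p^{1+\kappa}.\tag{14}
$$

The first bound holds for every small $p$. So the moments of $[\psi]_{B(0,s)}$ grow at most as $\exp(s^{a'/2})$. The sums defining $D$ and $\Pi$ therefore converge in every $L^m$, and $M\psi=0$.

Complex conjugation and euclidean motions preserve admissibility. Hence the increments of $\psi$ are real and covariant under these motions.

Average the identity $(u^q,Au^q)=p^2(u^q,e_q)$, and use (12), (14) and isotropy. The result is

$$
c_q^2\,[Dk^2-\varepsilon+I(k)]=c_q+O(p^\kappa).
$$

With the lower bound in (13), this gives

$$
c_q=\frac1{Dk^2-\varepsilon+I(k)}+O(p^\kappa)\tag{15}
$$

and $D\le D_0$. The upper bound in (13), at $\varepsilon=0$ and at a $k$ with $I(k)<1/2$, gives $D>0$.

### C. Reduction to weak disorder

In this subsection and the next, the arguments of kernels are measured in units of $1/p$. The box then has volume $\mathcal V=(pL)^d$, and

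$$
T(x,x')=\beta p^{2-d}\big(\chi_\ell(\cdot-x/p),A^{-1}\chi_\ell(\cdot-x'/p)\big).
$$

We define a local kernel $T_b(x,x')$ by the same formula, with $A$ replaced by its compression to the particles within rescaled distance $2b$ of $(x+x')/2$. We set $T_b(x,x')=0$ in three cases:

- $|x-x'|>b$;
- the compression violates the lower bound of Lemma 1;
- the support of either $\chi_\ell$ contains more than twice its mean number of particles.

This kernel is real and symmetric, and it depends only on the particles within distance $3b$ of $x$. It is bounded by a constant, as are its first two derivatives in $\varepsilon$.

We compare it with $T$ by the Combes–Thomas argument [16]. If $\varphi$ has Lipschitz constant $\mu p$ in the original units, the Hermitian part of $e^\varphi Ae^{-\varphi}$ has entries $A_{yy'}\cosh(\varphi(y)-\varphi(y'))$. With overwhelming probability it differs from $A$, as a form, by at most $C\mu^2p^2m$. For a small constant $\mu$ it is therefore at least $p^2/2$.

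It follows that the entries of $A^{-1}$, and of the inverses of its compressions, are bounded by $2p^{-2}e^{-\mu p|y-y'|}$. By the resolvent identity, $T-T_b$ and $\partial_\varepsilon(T-T_b)$ are $O(p^\infty)$ with overwhelming probability, both pointwise and in norm.

The mean $\mathbb ET_b$ is a Fourier multiplier. Its symbol $t(k,\varepsilon)$ is radial, is defined for all real $k$, and has derivatives up to second order that are $\prec1$. By (12) and (15), for bounded $k$,

$$
t(k,\varepsilon)=\frac{I(k)}{Dk^2-\varepsilon+I(k)}+O(p^\kappa).
$$

By interpolation, the first derivatives converge as well. For large $k$, the bound $A\ge p^2$ gives $|t|\le1/2$.

We can therefore choose $\varepsilon_p\to D$ with $t(1,\varepsilon_p)=1$. Put $h=1-t(\cdot,\varepsilon_p)$ and $\tau_p=\partial_\varepsilon t(1,\varepsilon_p)$. Then

$$
|h(k)|\asymp\min\big(\big||k|-1\big|,1\big),\qquad h'(1)\to2D\tau,\qquad\tau_p\to\tau.\tag{16}
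$$

The fluctuation $V=T_b-\mathbb ET_b$ is small:

$$
\sup_{x,x'}|V(x,x')|\prec\lambda,\qquad\|V\|\prec\lambda,\qquad\|\partial_\varepsilon V\|\prec\lambda^{1/2}.\tag{17}
$$

To prove this, let $g_1,g_2$ be the two translates of $p^2\chi(\cdot/\ell)$ occurring in $T(x,x')$. Then $T(x,x')=Cp^{d-2}(g_1,A^{-1}g_2)$. Fourier decomposition and Lemma 3 give $\Lambda(A^{-1}g_j)\prec p$.

By (10), resampling one cell changes $(g_1,A^{-1}g_2)$ by $\prec p^2$. The change in the range of summation obeys the same bound. Thus $T_b(x,x')$ changes by $\prec p^d$, and it depends on $\prec p^{-d}$ cells. The Efron–Stein inequality gives $V(x,x')\prec\lambda$.

Uniformity in $x,x'$ follows from a net argument applied to the smooth kernel $T$. The norm bound follows from the finite range of $V$. The last bound in (17) follows by taking a finite difference in $\varepsilon$ with step $\lambda^{1/2}$.

### D. The line shape

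Fix $\varepsilon=\varepsilon_p$. Let $|\zeta|\prec\lambda^2$ and $\operatorname{Im}\zeta\ge\lambda^2/C$, and put

$$
R=(1-T_b-\zeta)^{-1}=(h-V-\zeta)^{-1}.
$$

The mean $\mathcal G=\mathbb ER$ is a Fourier multiplier $\mathcal G(k)$. Define the scattering intensity

$$
P(k,k')=\mathcal V^{-1}\,\mathbb E|(e_{k'},Ve_k)|^2 .
$$

It is the Fourier transform of the covariance of the kernel $V$, which has range $O(b)$. Hence it extends to all real momenta, and

$$
|P|+|\nabla P|\prec\lambda^2,\qquad\mathcal V^{-1}\sum_{k'}P(k,k')\prec\lambda^2 .
$$

**Proposition.** *Let $k_0$ be the unit vector along $p$. There is a real $\sigma_p\prec\lambda^2$, independent of $\zeta$, such that*

$$
\mathcal G(k_0)=-\frac{1+o(1)}{\zeta+\sigma_p+i\gamma_p},\qquad\gamma_p=\pi\int\frac{dk}{(2\pi)^d}P(k_0,k)\,\delta(h(k)).
$$

*Proof.* **Step 1: a weighted norm bound.** For $\lambda^2\le\eta\le1$, let $Y_\eta=(|h|+\eta)^{-1/2}$. Divide the box into cubes $Q$ of side between $10b$ and $20b$, with an even number along each edge. Let $Q^*$ be the union of $Q$ and its neighbours. A Hilbert–Schmidt estimate on $|k|\le2$, using (16), gives

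$$
\|1_{Q^*}Y_\eta\|\prec1.\tag{18}
$$

The operators $Z_Q=Y_\eta1_QV1_{Q^*}Y_\eta$ are centred, and they are independent within each of the $2^d$ parity classes of cubes. By (17) and (18), both $\sum Z_QZ_Q^*$ and $\sum Z_Q^*Z_Q$ have norm $\prec\lambda^2\|Y_\eta\|^2\le\lambda^2/\eta$. Their traces are polynomially bounded. The Khintchine inequality, with $m$ arbitrarily large, yields

$$\|Y_\eta VY_\eta\|\prec\lambda\eta^{-1/2}.$$

Choose $\eta=\lambda^2p^{-\delta}$. With overwhelming probability this norm is below $1/2$. The resolvent $R_1$ at $\zeta=i\eta$ then satisfies $\|Y_\eta^{-1}R_1Y_\eta^{-1}\|\le5$. Moreover,

$$
R=R_1+(\zeta-i\eta)R_1^2+(\zeta-i\eta)^2R_1RR_1,
$$

so that $\|Y_\eta^{-1}RY_\eta^{-1}\|\le Cp^{-\delta}$. Since $\delta$ is arbitrary, with $Y=Y_{\lambda^2}$ we have

$$
R=Y\mathcal BY,\qquad\|\mathcal B\|\prec1.\tag{19}
$$

**Step 2: the kernel of $R$.** With $a_\zeta=(1-\zeta)^{-1}$,

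$$
R=a_\zeta+g,\qquad g=a_\zeta^2\,(T_b+T_bRT_b).
$$

By (18), $\|YT_b(\cdot,y)\|_2\prec1$ and $\|T_bY\|_{2\to\infty}\prec1$. Also $\|T_bY\|_{2\to2}\prec\lambda^{-1}$.

We claim that $\|T_bY\|_{2\to8}\prec1$. Away from $|k|=1$ this is Young's inequality. Near $|k|=1$, decompose into dyadic shells of thickness $s\ge\lambda^2$. By stationary phase, a smooth cutoff to such a shell has a kernel bounded by

$$C_j\,s\,(1+|x|)^{-(d-1)/2}(1+s|x|)^{-j}\qquad\text{for every }j.$$

Its $L^4$ norm is $\prec s$, also after periodization. Young's inequality and a $TT^*$ argument show that the projection on the shell maps $L^2$ to $L^8$ with norm $\prec s^{1/2}$. On the shell $Y\le Cs^{-1/2}$, and summing over shells proves the claim.

By (19), the columns of the symmetric kernel $g$ have $L^\infty$ and $L^8$ norms $\prec1$, and $L^2$ norm $\prec\lambda^{-1}$. Interpolating,

$$
\|g(\cdot,y)\|_4^4\prec\lambda^{-4/3}.\tag{20}
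$$

**Step 3: concentration.** Resample the particles in one cube $Q$, and denote the new quantities by primes. Since $R'-R=R'(V'-V)R$, the kernel $g(x,y)$ changes by at most

$$
C\sup|V'-V|\,\Big(1_{Q^*}(x)+\int_{Q^*}|g'(x,\cdot)|\Big)\Big(1_{Q^*}(y)+\int_{Q^*}|g(\cdot,y)|\Big).
$$

Square, average and sum over $Q$. The Efron–Stein and Hölder inequalities, with (17) and (20), give

$$
\mathbb E|g(x,y)-\mathbb Eg(x,y)|^2\prec\lambda^2\lambda^{-4/3}=\lambda^{2/3}.\tag{21}
$$

**Step 4: the Dyson equation.** Let $U=Re_k$. Stationarity gives $\mathbb EU=\mathcal G(k)e_k$ and $\mathbb E|U(x)|^2\le C\lambda^{-4}$. Furthermore,

$$
(h(k)-\zeta)\,\mathcal G(k)=1+\mathbb E(VU)(0).
$$

Now let primes denote resampling in $B(0,3b)$. The row $V(0,\cdot)$ is centred and independent of $U'$. Since $U=U'+R'(V-V')U$,

$$
\mathbb E(VU)(0)=\mathbb E\big(VR'(V-V')U\big)(0).
$$

All integrations on the right are confined to $B(0,7b)$. By (21) and the Cauchy–Schwarz inequality, replacing $R'$ by $\mathcal G$ costs $\prec\lambda^2\lambda^{1/3}\lambda^{-2}=\lambda^{1/3}$.

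Next replace $U$ by $U''$, obtained by a fresh resampling of $B(0,9b)$. The difference $R''(V-V'')U$ has pointwise root mean square $\prec\lambda^{-1}$, so this costs $\prec\lambda$.

The function $U''$ is independent of $V(0,\cdot)$ and $V-V'$, and it can be replaced by its mean. The term containing $V'$ then has mean zero. We are left with

$$
\big(h(k)-\zeta-\Sigma(k)\big)\,\mathcal G(k)=1+O(\lambda^{1/4}),\qquad\Sigma(k)=\mathcal V^{-1}\sum_{k'}P(k,k')\,\mathcal G(k'),\tag{22}
$$

uniformly in $k$. Here $\Sigma$ is the symbol of $\mathbb E(V\mathcal GV)$.

**Step 5: solution.** The kernel of $\mathbb E(V\mathcal GV)$ has range $7b$ and size $\prec\lambda^2$. So $\Sigma$ extends to real $k$ with $|\Sigma|+|\nabla\Sigma|\prec\lambda^2$. On the reciprocal lattice $\operatorname{Im}\Sigma\ge0$, because $P\ge0$ and $\operatorname{Im}\mathcal G\ge0$. Consequently

$$
|h-\zeta-\Sigma|^{-1}\prec(|h|+\lambda^2)^{-1}.
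$$

Insert the first equation of (22) into the second, at $k_0$. The error term contributes $\prec\lambda^{2+1/4}$. Split the remaining sum with a fixed smooth cutoff near $|k'|=1$.

Away from the sphere, replace the denominator by $h(k')$. This costs $\prec\lambda^4$ and leaves a real number independent of $\zeta$.

Near the sphere, replace $\Sigma(k')$ by $\Sigma(k'/|k'|)$, again at a cost $\prec\lambda^4$. Then replace the sum by an integral. The lattice spacing $2\pi/(pL)$ is so small that this error is negligible. Along each ray the integral has the form

$$\int\frac{\varphi(h)\,dh}{h-z'},\qquad\operatorname{Im}z'>0,\quad|z'|\prec\lambda^2,$$

where $\varphi$ is compactly supported with Lipschitz norm $\prec\lambda^2$. It differs from its value at $z'=i0$ by $\prec\lambda^4$.

Therefore $\Sigma(k_0)=\sigma_p+i\gamma_p+o(\lambda^2)$. Since $h(k_0)=0$, Eq. (22) proves the proposition. ∎

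### E. The vertex

We return to the original units. Let $q=pk$ and $q'=pk'$ be reciprocal lattice vectors with $|k|,|k'|=1+o(1)$, and put $F=p^2(e_{q'},u^q)$. Up to negligible errors,

$$
P(k,k')=(pL)^{-d}\,p^{2d-4}\,\frac{I(k)I(k')}{\rho^2}\,\mathbb E|F-\mathbb EF|^2.\tag{23}
$$

In the covariance identity, translation invariance lets us take $w$ uniform in $B_*$. The law of $\mathcal X\cup\{w\}$ then has density $|\mathcal X\cap B_*|/\rho$ with respect to the Poisson law. So (12) and (14) also hold after the insertion.

Apply (9) with $v=u^{q'}$ on $\mathcal X$ and $u'=u^q$ on $\mathcal X\cup\{w\}$. With $K=\chi_\ell*\chi_\ell$, we find

$$
\begin{aligned}
\Delta_wF={}&-\sum_{y\in\mathcal X}f(y-w)\,\overline{[v(y)-v(w)]}\,[u'(y)-u'(w)]+\varepsilon_pp^2\,\overline{v(w)}u'(w)\\
&+p^2\,\overline{v(w)}\Big[e_q(w)-\beta\!\!\sum_{y\in\mathcal X\cup\{w\}}\!\!K(w-y)u'(y)\Big]\\
&+p^2\,u'(w)\,\overline{\Big[e_{q'}(w)-\beta\sum_{y\in\mathcal X}K(w-y)v(y)\Big]}.
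\end{aligned}
$$

By (15), $c_q$ and $c_{q'}$ tend to $\tau=1/I(1)$. By (12), the brackets in the last two lines therefore tend to zero. Inserting (12) and (14) in the first line gives, in $L^2$,

$$
p^{-2}\Delta_wF=-\tau^2\,(k'\cdot\Pi k-D)+o(1).\tag{24}
$$

Write $\Pi_s=\Pi(\mathcal X_s,w)$. The covariance identity and (23) yield

$$
P(k,k')=\frac{\tau^2\lambda^2}\rho\Big(\int_0^1\mathbb E\big[(k'\cdot\Pi k-D)(k'\cdot\Pi_sk-D)\big]ds+o(1)\Big).
$$

The gradient bound on $P$ extends this formula to the whole unit sphere.

Average over $k'$. The cross terms are odd and vanish. By isotropy, the remaining terms give $D^2+\Theta$. Since $h'(1)\to2D\tau$, we conclude that

$$
\gamma_p=(\tau\gamma+o(1))\,\lambda^2.\tag{25}
$$

The map $F\mapsto\mathbb E[F(\mathcal X_s)\,|\,\mathcal X]$ is the square of the self-adjoint map with parameter $\sqrt s$. Hence the integrand in (4) is nonnegative, and $\Theta\ge0$.

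### F. Back to the structure factor

Fix $z_0$ in the upper half-plane, and define

$$
E_p=p^2(\varepsilon_p-\sigma_p/\tau_p),\qquad z=E_p+p^{d+2}z_0,\qquad\zeta=-\sigma_p+\tau_p\lambda^2z_0 .
$$

Then $z/p^2=\varepsilon_p+\zeta/\tau_p$. Taylor's formula gives

$$
T(z/p^2)-T_b-\zeta=\frac\zeta{\tau_p}\big(\partial_\varepsilon t-\tau_p+\partial_\varepsilon V\big)
$$

up to an operator of norm $\prec\lambda^4$.

By (16), $|\partial_\varepsilon t-\tau_p|\prec|h|$. The operator $Rh=1+\zeta R+RV$ has norm $\prec\lambda^{-1}$. By (7), $\|(1-T(z/p^2))^{-1}\|\le C\lambda^{-2}$. The resolvent identity and (17) now imply

$$
\big\|(1-T(z/p^2))^{-1}-R\big\|\prec\lambda^{-3/2}=o(\lambda^{-2}).
$$

Combining this with (8), the proposition and (25), we obtain

$$
p^{d+2}\,\mathbb E\Big[\frac N{\rho L^d}G(p,E_p+p^{d+2}z_0)\Big]\longrightarrow\frac1{z_0+i\gamma}.\tag{26}
$$

Appendix B shows that $p^{d+2}G$ converges to the same limit in probability, for the untruncated $f$ and for every box allowed by the theorem. The limit is the Stieltjes transform of the Lorentzian in (5). This completes the proof. ∎

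## III. Comparison with the 1/ρ expansion

Equation (24) is the exact on-shell form of the vertex of [2]. The term $D$ is due to the mass of the inserted particle. The term $k'\cdot\Pi k$ is due to its springs, with all rearrangements of the surrounding medium included.

As a check, neglect these rearrangements and replace sums by integrals. This is the formal leading order in $1/\rho$, and it gives

$$
D=D_0,\qquad\Pi=2D_0\mathbb 1,\qquad\Theta=4D_0^2/d .
$$

The vertex becomes $D_0p^2(2\cos\theta-1)$, where $\theta$ is the scattering angle. Up to its sign, this is the small momentum limit of the one-loop vertex $\rho[\hat f(p-q)-\hat f(q)]$.

In three dimensions the full width is then $2\Gamma=7c\,p^4/(12\pi\rho)$. For Gaussian springs this agrees with the high density value quoted in [7]. At finite density, (3) and (4) give the exact coefficient, against which the approximations of [5,6] can be tested.

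The theorem also excludes the $p^{d-1}$ regime of [2] at every fixed density. For any function $\varphi(p)\to\infty$, a frequency window of width $\varphi(p)\,p^{d+1}$ around $\omega_p$ asymptotically carries all the spectral weight. Thus neither a resummation of the series nor the rare holes can restore a broader line.

## IV. Discussion, conclusions and outlook

The Rayleigh law for this model had been supported by perturbation theory and by simulations. Under assumption (2) it is now a theorem at every density, together with the Lorentzian shape and an exact coefficient. The self-averaging of the line, assumed in [2], is part of the statement.

Since $\Theta\ge0$, density fluctuations alone impose a minimal damping. In three dimensions,

$$
\liminf_{p\to0}\frac{\Gamma}{c\,p^4}\ge\frac1{8\pi\rho},
$$

whatever the spring function in the class (2). This bound contains only the density and the speed of sound.

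The result has the following limitations.

- The convergence is weak. It resolves any fixed fraction of the line width, but it does not give pointwise values of $S$.
- We have not estimated how small $p$ must be at a given density. An apparent $p^2$ law at intermediate momenta, as discussed in [2], remains possible.
- The condition $a<d$ makes all moments of the local compliance finite. Gaussian springs in two dimensions are not covered.
- The displacements are scalar and the positions are uncorrelated.

The proof never uses a maximum principle, so an extension to vector displacements seems feasible. Central forces would require a Korn inequality in Appendix A.

## Appendix A: Geometric estimates

Write

$$
\mathcal E(U)=\sum_{y\in U}\sum_{y'}f(y-y')|v(y)-v(y')|^2,
$$

and let $U^s$ be the $s$-neighbourhood of $U$. Put $H(x)=|x-n(x)|$. With overwhelming probability, $H\le(\log1/p)^{2/(a+d)}$ everywhere, and every unit ball contains at most $b$ particles.

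Let $\mathrm{osc}(x)$ be the largest difference of $v$ between two particles in $B(x,H(x)+2)$. These particles are joined by a spring, so (2) gives

$$
\mathrm{osc}(x)^2\le W(x)\,\varpi(x),\tag{A1}
$$

where

$$
W=Ce^{CH^a},\qquad\varpi(x)=\sum_{y\in B(x,b)}\frac{\mathcal E(\{y\})}{(1+|x-y|)^{d+1}}.
$$

Since $a<d$, the variable $W$ has all moments and $\sup W\lesssim1$. Also $\int_U\varpi\le C\mathcal E(U^b)$.

Within distance one of $x$, the values of $v$ and $\tilde v$ differ from $\tilde v(x)$ by at most $\mathrm{osc}(x)$. Summing along segments gives

$$
[v]^2_{B(x,4b)}\lesssim\mathcal E(B(x,10b)),\qquad\int_U|\tilde v(x+x')-\tilde v(x)|^2dx\lesssim s^2\mathcal E(U^{s+2b})\tag{A2}
$$

for $s\ge\max(1,|x'|)$.

**Poincaré inequality.** On large scales the loss in (A2) can be removed. Put $m(x)=\sum_{y\in B(x,1)}m_y$. After truncating $H$ at $b$, the field $m^d+W^d$ has bounded moments and range of dependence $O(b)$.

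Fix $\delta>0$. By Rosenthal's inequality and a union bound, with overwhelming probability its averages over all balls of radius at least $p^{-\delta}$ are bounded. The bound is independent of $\delta$ once $p$ is small.

Let $U$ be a ball of radius $s\in[p^{-\delta},L/20]$, or an annulus with radii $2s$ and $5s$. Let $\langle\cdot\rangle$ denote the spatial average over $U^1$. The function $v_1=\chi*\tilde v$ satisfies $|\nabla v_1|\le C\,\mathrm{osc}$. With $v_*=\langle v_1\rangle$, the Hölder and Sobolev–Poincaré inequalities give

$$
\begin{aligned}
\langle m|v_1-v_*|^2\rangle&\le\langle m^d\rangle^{1/d}\big\langle|v_1-v_*|^{\frac{2d}{d-1}}\big\rangle^{\frac{d-1}d}\\
&\le Cs^2\big\langle|\nabla v_1|^{\frac{2d}{d+1}}\big\rangle^{\frac{d+1}d}\le Cs^2\langle W^d\rangle^{1/d}\langle\varpi\rangle .
\end{aligned}
$$

For $x\in B(y,1)$ we have $|v(y)-v_1(x)|\le\mathrm{osc}(x)$, and $\sup(mW)\le s^2$. Hence

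$$
\sum_{y\in U}m_y|v(y)-v_*|^2\le Cs^2\,\mathcal E(U^{2b}).\tag{A3}
$$

**Proof of Lemma 1.** With overwhelming probability, for every $x$,

$$
\sum_y\chi_\ell(x-y)\ge\rho/2,\qquad\sum_{y\in B(x,2\ell)}m_y\le C\ell^d .
$$

The second bound gives $\|J\|\le C$. Let $v_*$ be the constant in (A3) for $B(x,\ell)$. The first bound gives

$$|v_*|\le C|J^*v(x)|+C\ell^{-d}\sum_{B(x,\ell)}|v-v_*|.$$

Therefore

$$
\ell^{-d}\sum_{y\in B(x,\ell)}m_y|v(y)|^2\le C|J^*v(x)|^2+C\ell^{2-d}\mathcal E(B(x,2\ell)).
$$

Integration over $x$ yields $m\le C_1(\ell^2M+JJ^*)$, with $C_1$ independent of $\nu$. Take $\beta=C_1(D_0+2)$ and $\nu<\min(1,\beta^{-1/2})$. ∎

**Proof of Lemma 2.** Write $\mathcal E_s=\mathcal E(B(x,s))$, and consider radii $r^{1/8}\le s\le r^2/10$. Let $U$ be the annulus around $x$ with radii $2s$ and $5s$. Let $\vartheta$ equal one on $B(x,3s)$, vanish outside $B(x,4s)$, and have slope at most $1/s$.

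Test $Mv$ against $\vartheta^2(v-v_*)$, where $v_*$ is any average of values of $v$ in $B(x,6s)$. This gives the Caccioppoli inequality

$$
\mathcal E_s\le Cs^{-2}\sum_{y\in U}m_y|v(y)-v_*|^2+\Lambda^2/r.\tag{A4}
$$

The last term bounds the contribution of $Mv$, which is $\lesssim s^{d+1}p^{1/2}\Lambda^2\le\Lambda^2/r^2$.

By (A3), $\mathcal E_s\le C(\mathcal E_{6s}-\mathcal E_s)+\Lambda^2/r$. Move the term $C\mathcal E_s$ to the left and iterate. There is $\alpha\in(0,1]$, independent of $\delta$, such that

$$
\mathcal E_{r_0}\le C(r_0/r_1)^\alpha\mathcal E_{r_1}+C\Lambda^2/r,\qquad r_0=r^{1/8},\quad r_1=r^{1+\alpha/(2d)}.\tag{A5}
$$

Put $\Xi=\sup_{B(x,r^2)}|\nabla v_r|$. For $s\ge r_1$, use (A4) with $v_*=v_r(x)$, and estimate $\tilde v-v_r$ by (A2). This gives

$$
\mathcal E_s\lesssim s^d\,\Xi^2+(r/s)^2\mathcal E_{6s}+\Lambda^2/r .
$$

Here $(r/s)^2\le r^{-\alpha/d}$. Iterate a sufficiently large fixed number of times, and bound the last energy by $\mathcal E_s\lesssim s^d\Lambda^2$. We obtain $\mathcal E_{r_1}\lesssim r_1^d\,\Xi^2+\Lambda^2/r$.

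Together with (A2) and (A5), this yields

$$
[v]^2_{B(x,4b)}\lesssim r^{d-3\alpha/8}\,\Xi^2+\Lambda^2/r .
$$

The lemma follows for small $p$. ∎

## Appendix B: Large boxes and self-averaging

Let $L_0$ be the box size used in Section II. Now take any $L\ge p^{-11(d+2)}$, with the full spring function. Place $\lfloor L/L_0\rfloor^d$ disjoint cubes of side $L_0$ in the box. They cover all but a fraction $o(1)$ of it.

Let $M_j$ be the periodic, truncated matrix formed from the $N_j$ particles of the $j$-th cube. With $z$ as in Section II F, put $u_j=(M_j-z)^{-1}e_p$. Then $\|u_j\|\le Cp^{-d-2}N_j^{1/2}$.

Choose cutoffs $\vartheta_j$ with slope $O(L_0^{-1/2})$. They vanish within distance $2b$ of the boundary of their cube and equal one beyond distance $L_0^{1/2}$ from it. Set $U=\sum_j\vartheta_ju_j$, and let $M^b$ be the truncated matrix of the large box. Then

$$
(M-z)U-e_p=\Big(\sum_j\vartheta_j-1\Big)e_p+\sum_j[M_j,\vartheta_j]u_j+(M-M^b)U .
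$$

Per unit volume, the three terms have mean square norms $o(1)$, $\prec L_0^{-1}p^{-2(d+2)}$ and $O(p^\infty)$, respectively. All three tend to zero.

Apply $(M-z)^{-1}$, whose norm is $O(p^{-d-2})$, and take the scalar product with $e_p$. Removing the cutoffs from $(e_p,U)$ produces another error of the same negligible order, by the Cauchy–Schwarz inequality. Hence

$$
\frac{p^{d+2}}{\rho L^d}\,\mathbb E\Big|\big(e_p,(M-z)^{-1}e_p\big)-\sum_j(e_p,u_j)\Big|\longrightarrow0 .
$$

The variables $-p^{d+2}(e_p,u_j)/(\rho L_0^d)$ are independent and identically distributed, with bounded second moment. Their number diverges, and by (26) their mean tends to $(z_0+i\gamma)^{-1}$. Since $N/\rho L^d\to1$ in probability, the law of large numbers gives

$$
p^{d+2}G(p,E_p+p^{d+2}z_0)\longrightarrow\frac1{z_0+i\gamma}
$$

in probability.
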